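\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\newcommand{\Pb}{\mathbb P}
\newcommand{\dd}{\mathbf d}
\newcommand{\gs}{\mathfrak n}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\DeclareMathOperator{\osc}{osc}

\begin{document}

\title[Closed orbits in short intervals]{An optimal local limit theorem and closed orbits in short intervals for contact Anosov flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $C^\infty$ contact Anosov flow, in any dimension, and every Gibbs measure, we prove a local limit theorem for return times that holds down to the smallest exponential scale allowed by the entropy. We deduce that every interval $(T,T+e^{-\theta T})$ contains at least $1-o(1)$ times the expected number of periods of closed orbits, provided $1/\theta>2/h+2/\chi$. Here $h$ is the topological entropy and $\chi$ is the least positive Lyapunov exponent of the measure of maximal entropy. In particular, on every closed manifold of curvature at most $-1$, the lengths of closed geodesics fill intervals as short as those reached by the classical trace formula estimate in constant curvature $-1$. No pinching is assumed.
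\end{abstract}

\maketitle

\section{Introduction}

\subsection{Main results}
A weakly mixing Anosov flow of entropy $h$ has asymptotically $e^{hT}/hT$ closed orbits of period at most $T$ \cite{Mar,PP}. So one expects about $\delta e^{hT}/T$ periods in the interval $(T,T+\delta)$, and one asks how small $\delta$ may be. On a closed hyperbolic manifold of dimension $d+1$, the classical remainder estimate from Selberg's trace formula allows $\delta=e^{-\theta T}$ for every $\theta<d/(2d+2)$ \cite{Ran,GW}.

In variable curvature, Dolgopyat's method \cite{Dol} gives such a statement for some $\theta>0$. This was shown for surfaces by Pollicott and Sharp \cite{PSh}, for further hyperbolic flows by Petkov and Stoyanov \cite{PSt}, and is now available for all smooth contact Anosov flows \cite{Sto,Wu}. The exponent produced in this way is not explicit.

Explicit estimates entered the subject with Tsujii's theorem \cite{Tsu}, which sharpens Liverani's exponential mixing theorem \cite{Liv}. It bounds the essential spectral radius of the transfer operator of a contact Anosov flow by the inverse square root of the least unstable Jacobian. This is square root cancellation for the contact volume. Closed orbits, however, follow the measure of maximal entropy, which is usually singular. For the operator that counts them, the same approach confines the high frequency spectrum to the left of half the largest expansion rate of unstable volume (see Faure and Tsujii \cite{FT}). Without pinching this number may exceed $h$, and the bound is then void.

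In this paper we show that the equidistribution predicted by square root cancellation holds for every Gibbs measure. This gives explicit exponents for closed orbits of all contact Anosov flows.

Let $F^t$ be the Reeb flow of a $C^\infty$ contact form $\alpha$ on a closed connected manifold $M$ of dimension $2d+1$. We work on an invariant set $\Omega$ of one of two kinds:
\begin{itemize}
\item[(A)] the flow is Anosov and $\Omega=M$;
\item[(B)] $d=1$, and $\Omega$ is a hyperbolic basic set other than a closed orbit.
\end{itemize}
Let $h$ be the topological entropy on $\Omega$, and let $\chi$ be the least positive Lyapunov exponent of the measure of maximal entropy. Let $N(T,\delta)$ be the number of primitive closed orbits in $\Omega$ with period in $(T,T+\delta)$.

\begin{theorem}\label{main}
{\rm(a)} If $1/\theta>2/h+2/\chi$, then
\[
N(T,e^{-\theta T})\ge (1-o(1))\,e^{(h-\theta)T}/T\qquad\text{as }T\to\infty .
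\]
After removing a family of closed orbits of density zero, the count is asymptotic to $e^{(h-\theta)T}/T$.

{\rm(b)} If $1/\theta>1/h+2/\chi$, then $N(T,e^{-\theta T})\sim e^{(h-\theta)T}/T$ as $T\to\infty$ outside a set of Lebesgue density zero.
\end{theorem}

For a geodesic flow in curvature at most $-1$ we have $h\ge d$ and $\chi\ge1$. So we recover the classical exponent of constant curvature.

\begin{corollary}
On every closed Riemannian manifold of dimension $d+1$ with sectional curvature at most $-1$, conclusion {\rm(a)} holds for all $0<\theta<d/(2d+2)$, and conclusion {\rm(b)} for all $0<\theta<d/(2d+1)$.
\end{corollary}

If $d=1$, Ruelle's inequality gives $\chi\ge h$. In the variable $x=e^{hT}$, part (a) then covers all intervals of length $x^{3/4+\epsilon}$, and part (b) almost all intervals of length $x^{2/3+\epsilon}$. Moreover, for a smooth flow without fixed points on a closed $3$-manifold, a positive topological entropy is the supremum of the entropies of its basic sets. This is Katok's horseshoe theorem for flows \cite{LY,LS}. Hence case (B) gives a result with no hyperbolicity assumption.

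\begin{corollary}
Let a $C^\infty$ Reeb flow on a closed $3$-manifold have topological entropy $h>0$, and let $0<\theta<h/4$. Then $(T,T+e^{-\theta T})$ contains the periods of at least $e^{(h-\theta-o(1))T}$ primitive closed orbits. This applies to every smooth Riemannian metric on a closed surface of genus at least two.
\end{corollary}

Part (a) gives no upper bound for the full count in an individual interval. So it does not yield a zero-free strip for the zeta function, and it does not improve on what is known in constant curvature.

Theorem \ref{main} comes from the following local limit theorem. Code the flow by a mixing subshift of finite type $(\Sigma,\sigma)$ with return time $\tau$, as in Section \ref{s:coding}. Let $\mu$ be the Gibbs measure of a H\"older potential on $\Sigma$, let $h_\mu$ be its entropy, and put $\bar\tau=\int\tau\,d\mu$. The past of $x\in\Sigma$ determines a local strong unstable leaf. Let $X_m(x)$ be the time that the orbit of $x$ takes from this leaf to its $m$-th return (see \eqref{X}). Let $\nu^m_x$ be the conditional law of $X_m$ given all $x_i$ with $i\le0$ or $i\ge m$. Thus $\nu^m_x$ describes the times at which a given unstable leaf meets a given stable leaf. Let $\gs_m$ be the normal density with mean $m\bar\tau$ and variance $m\varsigma^2$, where $\varsigma^2$ is the asymptotic variance of $\tau$.

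\begin{theorem}\label{llt}
We have $\varsigma^2>0$. For each $\epsilon>0$, uniformly for $e^{-(1-\epsilon)h_\mu m}\le\delta\le1$,
\[
\int_\Sigma\int_{\mathbb R}\Bigl|\frac{\nu^m_x([t,t+\delta])}{\delta}-\gs_m(t)\Bigr|\,dt\,d\mu(x)\longrightarrow0\qquad(m\to\infty).
\]
\end{theorem}

The exponent $h_\mu$ is optimal for every flow and every $\mu$. Indeed, by the Shannon--McMillan--Breiman theorem, most of the mass of a typical $\nu^m_x$ sits on $e^{(h_\mu+o(1))m}$ points.

The idea of the proof is to apply Dolgopyat's cancellation at the frequency $1/\hbar$ separately inside each time window of length about $\hbar$. If there are many more orbit segments than windows, the pigeonhole principle forces many segments to arrive in the same window. By the contact condition, their unstable leaves have different slopes, so their phases drift apart as the orbits continue. We use the resulting cancellation only to smooth out a single window. A very weak gain suffices for this, which is why no constant from Dolgopyat's method enters the exponents.

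\subsection{Plan of the proof}
Section \ref{s:coding} sets up the coding and the charts. In Section \ref{s:red} we reduce both theorems to an estimate on one range of frequencies, Theorem \ref{band}. In Section \ref{s:geom} we show that the leaves near a typical unstable leaf are described by a vector space of bounded dimension. Sections \ref{s:pre}--\ref{s:canc} prove Theorem \ref{band}: Section \ref{s:growth} is the pigeonhole argument and Section \ref{s:canc} is the cancellation.

\begin{remark}
The cancellation mechanism is Dolgopyat's \cite{Dol}, in a form close to that of Dyatlov and Jin \cite{DJ}. Markov approximations go back to Chernov \cite{Che}, and normal forms are used to study temporal distances by Tsujii and Zhang \cite{TZ}. Wu \cite{Wu} also uses polynomial approximation and counts favourable steps along paths. In fractal geometry, the closest relative of Theorem \ref{llt} is the projection theorem for uniformly perfect measures on directions, due to Orponen and Shmerkin \cite{OS} and to Cohen, Shmerkin, Wang and Zakharov \cite{CSWZ}. We do not use the results of these papers.
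\end{remark}

\section{Symbolic coding and Darboux charts}\label{s:coding}

\subsection{The coding}
We take a Markov family of small proper rectangles, each a union of pieces of strong stable leaves \cite{Bow,Rat}. It gives a subshift of finite type $\Sigma$, which we may take to be mixing, and H\"older maps $\pi:\Sigma\to\Omega$ and $\tau:\Sigma\to\mathbb R$ with $\pi(\sigma x)=F^{\tau(x)}\pi(x)$. The function $\tau$ depends only on the \emph{future} $x^+=(x_i)_{i\ge0}$. We call $x^-=(x_i)_{i\le0}$ the \emph{past}, and write $S_m\tau$ for Birkhoff sums.

A past $s$ and a future $u$ with $s_0=u_0$ form a sequence $(s,u)$. A word $b=(b_0,\dots,b_r)$ has length $|b|=r$. Concatenations such as $sb$ and $bu$ overlap in one symbol, and $[b]$ is the set of futures beginning with $b$. Two pasts \emph{agree to depth $k$} if they agree on $[-k,0]$. The points $\pi(s,u)$ and $\pi(s',u)$ lie on one local strong stable leaf, and we write $\rho(s,s';u)$ for their distance. For fixed $s$, the points $\pi(s,u)$ lie on one local weak unstable leaf and form an \emph{unstable fibre}.

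We use three standard properties, which hold for some word $w_*$ and constant $C_0$.
\begin{itemize}
\item[(M1)] In case (A), each unstable fibre, projected along the flow to a strong unstable leaf, contains a ball of fixed radius. In case (B), for each $L$ it contains $L$ points whose mutual distances are bounded below in terms of $L$.
\item[(M2)] For large $k$, if $w_*$ occurs in $s_{[-2k,-k]}$ and $\rho(s,s';u)\le e^{-C_0k}$ for some $u$, then $s$ and $s'$ agree to depth $k$.
\item[(M3)] Distinct primitive periodic $\sigma$-orbits containing $w_*$ code distinct primitive closed orbits, whose periods are the sums of $\tau$.
\end{itemize}
For $w_*$ we take a word whose cylinder is mapped away from the stable and unstable boundaries of the Markov flow boxes. A stable fibre is tiled by the images of earlier stable fibres, and an interior point of one tile lies in no other tile of the same generation. This gives (M2). The two boundaries are forward and backward invariant respectively. So a closed orbit that leaves them avoids them, and the coding is injective over it. This gives (M3).

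We write $\mu_s$ for the conditional law of the future given the past $s$. We freely use the standard properties of Gibbs measures \cite{PP}: bounded distortion, exponential $\psi$-mixing, the central limit theorem and large deviations. In particular $\mu_{s'}=(1+O(e^{-\lambda k}))\mu_s$ if $s$ and $s'$ agree to depth $k$. Here and below, $\lambda>0$ is a lower bound for all rates of contraction, and $\Lambda$ is an upper bound for all rates of expansion, per unit time and per return.

\subsection{Temporal functions}
Fix a reference future $u^*$ for each initial symbol, and put
\[
D_s(u)=\sum_{i\ge1}\bigl[\tau(\sigma^{-i}(s,u))-\tau(\sigma^{-i}(s,u^*))\bigr].
\]
Then $F^{-D_s(u)}\pi(s,u)$ lies on the local strong unstable leaf $W_s$ of $\pi(s,u^*)$. The time in Theorem \ref{llt} is
\begin{equation}\label{X}
X_m(x)=D_{x^-}(x^+)+S_m\tau(x).
\end{equation}
With $c(s,b)=D_s(bu^*)+S_{|b|}\tau(bu^*)$, the definition gives
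\begin{equation}\label{coc}
D_s(bu)+S_{|b|}\tau(bu)=c(s,b)+D_{sb}(u),\qquad c(s,bb')=c(s,b)+c(sb,b').
\end{equation}
For $s_0=s'_0$ put $\dd_0(s,s')=\osc(D_s-D_{s'})$, where $\osc=\sup-\inf$. Since $D_s(u^*)=0$, this bounds both $\|D_s-D_{s'}\|_\infty$ and $|c(s,b)-c(s',b)|$. Also
\[
\dd_0(sb,s'b)=\osc_{[b]}(D_s-D_{s'})\le\min\{\dd_0(s,s'),\,Ce^{-\lambda|b|}\}.
\]

\subsection{Darboux charts}
As in \cite[Section 2]{Tsu}, we place each rectangle well inside a Darboux chart adapted to the splitting. We use coordinates $(\xi,\eta,t)\in\mathbb R^d\times\mathbb R^d\times\mathbb R$ with $\alpha=dt-\eta\cdot d\xi$, so the flow is generated by $\partial_t$. We may assume that $|d\eta|\le|d\xi|/10$ on unstable leaves and $|d\xi|\le|d\eta|/10$ on stable leaves.

The strong leaves are Legendrian. So over a fixed ball we have $W_s=\{t=G_s(\xi),\ \eta=\nabla G_s(\xi)\}$, and the derivatives of $G_s$ of each order are bounded uniformly in $s$. Let $\xi(s,u)$ be the $\xi$-coordinate of $\pi(s,u)$.

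\begin{lemma}\label{contact}
Let $g=G_s-G_{s'}$, $\xi=\xi(s,u)$ and $\rho=\rho(s,s';u)$. Then
\[
D_{s'}(u)-D_s(u)=g(\xi)+O(\rho^2)\qquad\text{and}\qquad C^{-1}\rho\le|\nabla g(\xi)|\le C\rho .
\]
\end{lemma}
\begin{proof}
Write $\pi(s,u)=(\xi,\eta,t)$ and $\pi(s',u)=(\xi',\eta',t')$. Then $\eta=\nabla G_s(\xi)$ and $t=G_s(\xi)+D_s(u)$, and likewise for $s'$. Integrating $\alpha=0$ along the stable leaf gives $t'-t=\eta\cdot(\xi'-\xi)+O(\rho^2)$. Taylor's formula gives $G_{s'}(\xi')-G_{s'}(\xi)=\eta'\cdot(\xi'-\xi)+O(\rho^2)$. Subtracting, we get the first claim. For the second, $\nabla g(\xi)$ differs from $\eta-\eta'$ by at most $|\xi-\xi'|/10\le|\eta-\eta'|/100$.
\end{proof}

For a word $a$, let $\Delta(a)$ be the $\dd_0$-diameter of the set of pasts ending in $a$. The next lemma is proved in the appendix.

\begin{lemma}\label{sep}
Let $\mu$ be the Gibbs measure of $-h\tau$, and let $\chi'<\chi$. Then $\Delta(x_{[0,r]})\le e^{-\chi'\bar\tau r}$ with $\mu$-probability tending to $1$ as $r\to\infty$.
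\end{lemma}

\section{Reduction to a range of frequencies}\label{s:red}

Fix a Schwartz function $\varphi$ whose Fourier transform equals $1$ on $[-1,1]$ and vanishes outside $[-2,2]$. Put $\varphi_j(t)=e^j\varphi(e^jt)$ and $\Psi_n=\varphi_n-\varphi_{\lceil0.9n\rceil}$. For an event $E$, a random variable $X$ and a $\sigma$-algebra $\cF$, put
\[
\langle E,X\mid\cF\rangle_\Psi=\E\int\bigl|\E[\mathbf 1_E\Psi(t-X)\mid\cF]\bigr|\,dt .
\]
This is at most $\|\Psi\|_1\Pb(E)$. It is subadditive over disjoint events and increases with $\cF$. It is unchanged if we add an $\cF$-measurable function to $X$, and it does not increase if we intersect $E$ with an event of $\cF$. Let $\cF_{a,b}$ be generated by the $x_i$ with $i\le a$ or $i\ge b$.

\begin{theorem}\label{band}
Let $\epsilon>0$ and $m(n)=\lceil(1+\epsilon)n/h_\mu\rceil$. There are an integer $C_*$ and events $\cG_n$, depending only on the $x_i$ with $|i|\le C_*n$, such that $\mu(\cG_n)\to1$ and, for large $n$,
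\[
\langle\cG_n,X_{m(n)}\mid\cF_{0,m(n)}\rangle_{\Psi_n}\le n^{-3}.
\]
\end{theorem}

We now deduce the two main theorems.

\begin{proof}[Proof of Theorem \ref{llt}]
We may assume $\epsilon<1$. Apply Theorem \ref{band} with $\epsilon/2$, and enlarge $C_*$ so that $m(n)\le C_*n$. Put $n_0=\lfloor(1-\epsilon/2)h_\mu m\rfloor$, so that $m(n_0)\le m$ for large $m$.

For $n\le n_0$ let $L(n)=\max\{1,\min\{n,\lfloor m/(3C_*n)\rfloor\}\}$, and let $a_i=3iC_*n$ for $0\le i<L(n)$. By \eqref{coc}, $X_m-X_{m(n)}\circ\sigma^{a_i}$ is measurable for $\cF_{a_i,a_i+m(n)}$. So are the events $\sigma^{-a_{i'}}\cG_n$ with $i'<i$. Split $\Sigma$ according to the first $i$ for which $\sigma^{a_i}x\in\cG_n$. The probability that there is none is at most $(C\mu(\cG_n^c))^{L(n)}$. Hence
\[
\int\|\Psi_n*\nu^m_x\|_1\,d\mu\le n^{-2}+C\bigl(C\mu(\cG_n^c)\bigr)^{L(n)}.
\]
Sum this along the sequence $n_{i+1}=\lceil0.9n_i\rceil$, stopping at an integer $n'\in[n_*,2n_*]$, where $n_*$ is a large constant. Each value of $L(n_i)$ occurs a bounded number of times. Therefore $\int\|(\varphi_{n_0}-\varphi_{n'})*\nu^m_x\|_1\,d\mu$ tends to $0$ as $n_*\to\infty$, uniformly in large $m$.

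Next, $\tau$ is aperiodic. Suppose that $e^{i\omega\tau}=e^{ia}\,g\circ\sigma/g$, with $\omega\ne0$ and $g$ a continuous unimodular function of the future. Then $e^{i\omega D_s(u)}=g(u)/g(u^*)$, so $e^{i\omega X_m}$ is $\cF_{0,m}$-measurable for every $m$. The Fourier transform of $\Psi_n$ equals $1$ at some integer multiple of $\omega$. So the bracket in Theorem \ref{band} is at least $\mu(\cG_n)$, a contradiction.

Hence $\varsigma^2>0$, and the classical local limit theorem applies \cite{GH}, \cite[Chapter 4]{PP}. Indeed, the characteristic function of $\nu^m_x$ is $\mathcal L_\omega^m(\varrho_se^{i\omega D_s})/\mathcal L_0^m\varrho_s$, evaluated at $(\sigma^mx)^+$. Here $s=x^-$, $\varrho_s$ is the uniformly H\"older density of $\mu_s$, and $\mathcal L_\omega$ is the normalized transfer operator twisted by $e^{i\omega\tau}$. The usual perturbation argument for bounded $\omega$ gives $\|\varphi_{n'}*\nu^m_x-\gs_m\|_1\to0$ for each fixed $n'$, uniformly in $x$.

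Thus $\int\|\varphi_{n_0}*\nu^m_x-\gs_m\|_1\,d\mu\to0$. Let $U_\delta$ be the uniform density on $[-\delta,0]$. We have $\|U_\delta*\varphi_{n_0}-U_\delta\|_1\le Ce^{-n_0}/\delta\to0$ and $\|U_\delta*\gs_m-\gs_m\|_1\to0$. The theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\mu$ be the Gibbs measure of $-h\tau$. The pressure is zero and $h_\mu=h\bar\tau$. Choose $\theta<\theta_1<\theta_2$, all satisfying the hypothesis. Put $\delta=e^{-\theta T}$, $\delta_1=e^{-\theta_1T}$ and $r=\lceil\theta_2T/(\chi\bar\tau)\rceil$.

Consider an integer $p=T/\bar\tau+O(\sqrt T)$ and write $p=m+m'+2r$. In part (a) we take $|m-m'|\le1$, and in part (b) we take $m'=\lfloor\log T\rfloor$. In both cases $h_\mu m\ge\theta_2T$ for large $T$. So Theorem \ref{llt} applies at the scale $\delta_1$ to $m$, and in part (a) also to $m'$.

\emph{A random periodic point.} Let $z,z'$ be independent with law $\mu$. Put $a=z_{[-r,0]}$, $s=z^-$ and $u=az^+$, and define $a',s',u'$ likewise. Given $z,z'$, draw a word $\gamma$ with the conditional law of $x_{[0,m]}$ given $x^-=s$ and $(\sigma^mx)^+=u'$. Independently, draw $\gamma'$ of length $m'$ in the same way from $s'$ and $u$. Let $y$ be the periodic sequence with period word $\gamma a'\gamma'a$.

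If $\sigma^px=x$, then $\mu_{x^-}[x_{[0,p]}]=e^{-hS_p\tau(x)}$. So distortion and $\psi$-mixing give, uniformly in such $x$,
\begin{equation}\label{weight}
\Pb(y=x)=(1+o(1))\,e^{-hS_p\tau(x)}.
\end{equation}
By \eqref{coc}, $S_p\tau(y)=c(y^-,\gamma a')+c(y^-\gamma a',\gamma'a)$. Replace the two pasts by $s$ and $s'$, and use \eqref{coc} again with the futures $z'^+$ and $z^+$. We get
\begin{equation}\label{period}
S_p\tau(y)=X+X'+Y+O(\Delta(a)+\Delta(a')),
\end{equation}
where $X=X_m(s,\gamma u')$, $X'=X_{m'}(s',\gamma'u)$ and
\[
Y=S_r\tau(u)+S_r\tau(u')-D_s(z^+)-D_{s'}(z'^+).
\]
With probability tending to $1$, the word $a$ contains $w_*$ and, by Lemma \ref{sep}, the error in \eqref{period} is $o(\delta_1)$. The variable $Y$ obeys the central limit theorem of $S_{2r}\tau$. By $\psi$-mixing, the law of $(s,u')$ is comparable to that of $(x^-,(\sigma^mx)^+)$. So Theorem \ref{llt} describes the law of $X$ given $z,z'$.

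\emph{Part {\rm(a)}.} Given $z,z'$, the variables $X$ and $X'$ are independent. Let $f$ and $f'$ be their laws convolved with $U_{\delta_1}$. With probability tending to $1$, these are $o(1)$-close in $L^1$ to $\gs_m$ and $\gs_{m'}$. In that case we have, \emph{at every point},
\[
f*f'\ge\min(f,\gs_m)*\min(f',\gs_{m'})\ge\gs_{m+m'}-o(p^{-1/2}).
\]
Since $\delta_1=o(\delta)$, averaging over $z,z'$ gives
\[
\Pb\bigl(T<S_p\tau(y)<T+\delta,\ y\text{ contains }w_*\bigr)\ge\delta\bigl(\gs_p(T)-o(p^{-1/2})\bigr).
\]
The non-primitive periodic points with $S_p\tau\le T+1$ number at most $e^{(h/2+o(1))T}$. This is negligible because $\theta<h/2$. By \eqref{weight} and (M3), for each fixed $B$,
\[
N(T,\delta)\ge\sum_{|p-T/\bar\tau|\le B\sqrt T}\frac{\delta e^{hT}}{p}\bigl(\gs_p(T)-o(p^{-1/2})\bigr).
\]
As $T\to\infty$ and then $B\to\infty$, the sum of $\gs_p(T)$ over this range tends to $1/\bar\tau$. This proves the lower bound.

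Now partition the half-line into consecutive intervals $[T_i,T_i+e^{-\theta_1T_i})$. In each, discard the orbits in excess of $e^{(h-\theta_1)T_i}/T_i$. By the lower bound for $\theta_1$, the remaining family has the asserted asymptotics. The flow is weakly mixing, since $\tau$ is aperiodic. So this family has density one by the prime orbit theorem \cite{PP}.

\emph{Part {\rm(b)}.} Let $\nu_p$ be the law of $S_p\tau(y)$, restricted to the event that $y$ is primitive and contains $w_*$. This event has probability tending to $1$, and $X'=O(\log T)$. So \eqref{period} and Theorem \ref{llt} give $\|U_{\delta_1}*\nu_p-\gs_p\|_1\to0$.

Let $\mathcal M$ be the measure with a mass $\ell e^{-h\ell}$ at the period $\ell$ of each primitive closed orbit, and let $W=[T,T+\sqrt T]$. Summing over $p$ as above gives $\int_W(1-U_{\delta_1}*\mathcal M)_+=o(\sqrt T)$. The prime orbit theorem gives $\int_WU_{\delta_1}*\mathcal M=(1+o(1))\sqrt T$. Hence $\int_W|1-U_{\delta_1}*\mathcal M|=o(\sqrt T)$. Averaging over the much longer intervals $(t,t+e^{-\theta t})$, $t\in W$, proves (b).
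\end{proof}

\section{A local geometric property of typical unstable leaves}\label{s:geom}

From now on $n$ is a large integer, and constants do not depend on it. Put $k=\lfloor n/(4C_0)\rfloor$. Let $\dd(s,s')=\dd_0(s,s')$ if $s$ and $s'$ agree to depth $k$, and $\dd(s,s')=\infty$ otherwise. Fix an integer $C_1$ such that $C_1n\ge k$ and pasts agreeing to depth $C_1n$ are within distance $e^{-2n}$.

\subsection{Tame pasts}
Given a constant $R$, we call a past $v$ \emph{tame} if there is a vector space $\cV$ of functions of the future, of dimension at most $R$, with the following two properties.
\begin{itemize}
\item[(T1)] For all $f\in\cV$ and all words $b$ with $b_0=v_0$,
\[
(\log n)^{-1}e^{-R|b|}\osc f\le\osc_{[b]}f\le(\log n)\,e^{-\lambda|b|}\osc f .
\]
\item[(T2)] If $\dd=\dd(v,s)<\infty$, then $\sup_u\rho(v,s;u)\le e^{n/20}\dd+e^{-2n}$. Moreover, the uniform distance from $D_s-D_v$ to $\cV$ is at most
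\[
e^{-2n}+\min\{e^{-\lambda k/3}\dd,\ e^{n/10}\dd^2\}.
\]
\end{itemize}

\begin{proposition}\label{tame}
For a suitable $R$, there is a compact set $\cT$ of tame pasts whose measure tends to $1$ as $n\to\infty$.
\end{proposition}

We use the normal form theorem of Kalinin and Sadovskaya \cite[Theorem 2.5]{KS}. Let a $C^\infty$ diffeomorphism $f$ preserve an ergodic probability measure whose negative exponents are $\chi_1<\dots<\chi_q<0$, and let $N>\chi_1/\chi_q$. Then there is a measurable family of $C^N$ diffeomorphisms $H_y$, from the stable manifold of almost every $y$ onto its tangent space, with $H_y(y)=0$ and with the following property. All the maps $H_{f^iy}\circ f^i\circ H_y^{-1}$, $i\ge1$, are polynomials of degree at most $\chi_1/\chi_q$.

\begin{proof}
Let $\hat\mu$ be the flow-invariant measure corresponding to $\mu$, and choose $t_0>0$ such that $F^{t_0}$ is ergodic. Let $k'=t_0\lfloor c_1n\rfloor$. We take $c_1>0$ so small that $\Lambda k'\le\min\{n/100,\lambda k/20\}$ and that time $k'$ contains at most $k/2$ returns. Take $N$ so large that $\lambda(N-1)k'\ge4n$, and apply the theorem to $F^{-t_0}$.

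Let $\ell(y)$ bound the $C^N$ norms of $H_y$ on a large fixed ball of the unstable leaf, and of $H_y^{-1}$ on the image. Let $\ell_n\to\infty$ so slowly that all constants $C(\ell_n)$ below are at most $\log n$. Choose $x$ with law $\mu$ and $t$ uniformly in $[0,1]$. Put $y=F^t\pi(x)$ and $y'=F^{-k'}y$. Both points have law at most $C\hat\mu$. So $\ell(y),\ell(y')\le\ell_n$ on a compact set of pairs $(x,t)$ of measure tending to $1$. We show that $v=x^-$ is then tame.

Project $\pi(v,u)$ along the flow to a point $z(u)$ of the strong unstable leaf of $y$, and put $\zeta=H_y\circ z$. Let $\cV$ consist of the functions $P\circ\zeta$, where $P$ is a polynomial of degree at most $N'=\lceil N\chi_1/\chi_q\rceil$.

The set $\zeta([b])$ has diameter at most $C(\ell_n)e^{-\lambda|b|}$. By (M1), it contains a ball of radius $e^{-\Lambda|b|}/C(\ell_n)$, or in case (B) it contains $N'+1$ points at least that far apart. By polynomial interpolation, on a ball of radius $C(\ell_n)$ containing the range of $\zeta$,
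\begin{equation}\label{remez}
|\nabla P|\le C(\ell_n)\,e^{N'\Lambda|b|}\osc_{[b]}(P\circ\zeta).
\end{equation}
This gives both inequalities of (T1) if $R$ is large. For the upper one we use \eqref{remez} with $|b|=0$.

Now let $\dd=\dd(v,s)<\infty$ and $\bar\rho=\sup_u\rho(v,s;u)$. Then $\bar\rho\le Ce^{-\lambda k}$. Write $v=v'b$ and $s=s'b$, where the word $b$ takes time $k'+O(1)$. Put $g=G_{v'}-G_{s'}$. By \eqref{coc} and Lemma \ref{contact},
\[
D_s(u)-D_v(u)=\mathrm{const}+g(\xi(v',bu))+O(e^{2\Lambda k'}\bar\rho^2),\qquad
\bar\rho\le C\sup_u|\nabla g(\xi(v',bu))|.
\]
Regard $g$ as a smooth function on the unstable leaf of $y'$. It is then evaluated at the points $F^{-k'}z(u)$, which lie within $Ce^{-\lambda k'}$ of $y'$. Replace $g\circ H_{y'}^{-1}$ by its Taylor polynomial of degree $N-1$. At these points, the error in the value and in the gradient is $o(e^{-3n})$. Compose with the polynomial map $H_{y'}\circ F^{-k'}\circ H_y^{-1}$ and use \eqref{remez}. We obtain $f\in\cV$ with
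\[
\|D_s-D_v-f\|_\infty\le Ce^{2\Lambda k'}\bar\rho^2+e^{-3n},\qquad
\bar\rho\le C(\ell_n)e^{\Lambda k'}\osc f+e^{-3n}.
\]
Hence $\bar\rho\le C(\ell_n)e^{\Lambda k'}(\dd+e^{-3n})+C(\ell_n)e^{3\Lambda k'-\lambda k}\bar\rho$. The last term can be absorbed, so $\bar\rho\le e^{2\Lambda k'}(\dd+e^{-3n})$. Inserting our two bounds on $\bar\rho$ in the first inequality gives (T2).
\end{proof}

For tame $v$, let $\cN(v)$ be the $\dd$-ball of radius $e^{-0.75n}$ about $v$. Fix $c_2>0$ so small that $(R+1)c_2n\le\min\{n/50,\lambda k/4,k/2\}$.

\begin{lemma}\label{near}
Let $v$ be tame.
\begin{itemize}
\item[(i)] If $e^{-1.2n}\le r\le r'$, an $r$-separated subset of $\cN(v)$ of diameter at most $r'$ has at most $(Cr'/r)^R$ elements.
\item[(ii)] If $s,s'\in\cN(v)$, then $\rho(s,s';u)\le e^{-0.6n}$ for all $u$. For all words $b$,
\begin{align*}
\dd(sb,s'b)&\le(\log n)\,e^{-\lambda|b|}\dd(s,s')+e^{-1.3n},\\
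\dd(s,s')&\le(\log n)\,e^{R|b|}\bigl(\dd(sb,s'b)+e^{-1.3n}\bigr).
\end{align*}
\item[(iii)] If $\dd(v,s)<\infty$, $|b|\le c_2n$ and $\dd(vb,sb)\le e^{-0.78n}$, then $s\in\cN(v)$.
\end{itemize}
\end{lemma}
\begin{proof}
On $\cN(v)$ the error in (T2) is at most $2e^{-1.4n}$. So (i) is the volume bound in the normed space $\cV$ modulo constants, and (ii) follows from (T1) and (T2). In (iii), they give for $\dd=\dd(v,s)$
\[
\dd\le C(\log n)\,e^{R|b|}\bigl(e^{-0.78n}+e^{-\lambda k/3}\dd\bigr).
\]
The last term can be absorbed, and the claim follows.
\end{proof}

\subsection{Regular pasts}
Let $A\ge1$ be a constant, to be fixed in Section \ref{s:pre}. Put
\[
l=\lceil A\log n\rceil,\qquad K=e^{(R+1)l}.
\]
Thus $K$ is bounded by a power of $n$. Throughout, $\hbar=e^{-j}$ with $0.9n\le j\le n$. Fix an integer $M_0\ge(R+13)/\lambda$. By Lemma \ref{near}(ii), for tame $v$ and $s,s'\in\cN(v)$,
\begin{equation}\label{freeze}
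\dd(s,s')\le2K\hbar\ \text{ and }\ |b|\ge M_0l\quad\Longrightarrow\quad\dd(sb,s'b)\le n^{-10}\hbar .
\end{equation}

\begin{proposition}\label{regular}
There is a set $\cR$ of pasts, called \emph{regular}, which depends only on $s_{[-C_1n,0]}$ and not on $j$, has measure tending to $1$, and satisfies the following.
\begin{itemize}
\item[(R1)] Each regular past is within $e^{-0.79n}$ of a tame past $v$ such that
\[
\Bigl|\int e^{i\omega(D_s-D_{s'})}\,d\mu_v\Bigr|\le1-n^{-1/3}
\]
whenever $s,s'\in\cN(v)$, $\hbar\le\dd(s,s')\le2K\hbar$ and $1\le\hbar|\omega|\le6$.
\item[(R2)] The set $\partial\cR$ of pasts within $e^{-0.85n}$ of both $\cR$ and its complement has measure at most $n^{-10}$.
\end{itemize}
\end{proposition}
\begin{proof}
Let $\kappa\to0$ sufficiently slowly with $n$. Call $u$ \emph{nice} for $v$ if at most $\kappa l$ of the pasts $vu_{[0,i]}$, $i\le2M_0l$, lie outside $\cT$. Let $\cT'$ be the set of $v\in\cT$ whose nice futures have $\mu_v$-measure at least $1/2$. By stationarity and Markov's inequality, the measure of $\cT'$ tends to $1$.

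We prove the inequality of (R1) for $v\in\cT'$. Let $f=\omega(D_s-D_{s'})$, and let $o_i$ be its oscillation on $[u_{[0,i]}]$. Then $o_0\ge1$, and $o_i\le6n^{-10}$ for $i\ge M_0l$ by \eqref{freeze}. Stop at the first $i$ for which $vu_{[0,i]}\in\cT$ and $o_i\le1/2$.

If $u$ is nice, we stop before time $2M_0l$. The preceding visit to $\cT$ was at most $\kappa l+1=o(\log n)$ steps earlier, and the oscillation then exceeded $1/2$. Lemma \ref{near}(ii), applied at that visit, gives $o_i\ge n^{-o(1)}$.

Now apply Lemma \ref{near}(ii) at the stopping time. It shows that $f$ oscillates by at most $o_i/4$ on each subcylinder of relative length $C\log\log n$. Take the two subcylinders that contain the maximum and the minimum of $f$. They have conditional measure at least $n^{-o(1)}$, and the values of $f$ on them differ by an amount between $o_i/2$ and $1/2$. So the mean of $e^{if}$ on the stopping cylinder has modulus at most $1-n^{-o(1)}$. The stopping cylinders of nice futures are disjoint and have total measure at least $1/2$. This proves the inequality.

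Finally, choose for each $s$ a past $\hat s$ that agrees with it to depth $C_1n$ and depends only on those symbols. By the pigeonhole principle there is $r\in[e^{-0.8n},2e^{-0.8n}]$ such that the set $\{|\dd(s,\cT')-r|\le2e^{-0.85n}\}$ has measure at most $n^{-10}$. Put $\cR=\{s:\dd(\hat s,\cT')\le r\}$.
\end{proof}

\section{Preliminaries to the proof of Theorem \ref{band}}\label{s:pre}

\subsection{Choice of constants}
Let $m=m(n)$. Let $Q$ be the least multiple of $l$ with $Q\ge m+C_1n+k$. For large $n$ we have $Q\le C_2n$, with $C_2$ independent of $A$. We fix $A\ge1$ with $25C_2/A\le\epsilon/4$.

For a sequence $x$ with past $s$ and for $0\le q\le Q$, put
\[
s_q=s\,x_{[0,q]},\qquad t_q=c(s,x_{[0,q]}),\qquad w_q=x_{[\min\{m,q-k\},\,q]} .
\]
From here on, $s_q$ denotes this past and not a symbol of $s$. We call $t_q$ the \emph{height} and $w_q$ the \emph{record} at time $q$. Note that $w_Q=x_{[m,Q]}$.

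The multiples of $l$ in $[0,Q]$ are called \emph{grid times}. A grid time $q$ is regular if $s_q\in\cR$. Let $\kappa_n\to0$ sufficiently slowly, and let $\cG_n$ be the event that at most $\kappa_nQ/l$ grid times are irregular. Then $\mu(\cG_n)\to1$ by Markov's inequality, and $\cG_n$ depends only on $x_{[-C_1n,Q]}$.

\subsection{Markov approximation}
Given $s$, let $\Pb=\Pb_s$ be the law of $x_{[0,Q]}$ when each new symbol is drawn with its conditional $\mu$-probability given the preceding $k+1$ symbols. The density of $\Pb$ with respect to $\mu_s$ is $1+O(ne^{-\lambda k})$. We call an event \emph{negligible} if its probability, averaged over $s$, is $O(n^{-6})$.

Put $\psi_j=\varphi_{j+1}-\varphi_j$. Its Fourier transform is supported in $1\le\hbar|\omega|\le6$.

\begin{proposition}\label{dyadic}
For $0.9n\le j<n$, the bracket $\langle\cG_n,t_Q\mid w_Q\rangle_{\psi_j}$, computed for $\Pb_s$ and averaged over $s$, is $O(n^{-6})$.
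\end{proposition}

This implies Theorem \ref{band}. Indeed, by \eqref{coc},
\[
X_m=t_Q+D_{s_Q}((\sigma^Qx)^+)-S_{Q-m}\tau(\sigma^mx).
\]
So $X_m-t_Q$ is $\cF_{0,m}$-measurable up to an error $e^{-2n}$, and such an error changes the bracket by $O(e^{-n})$. The conditional law of $x_{[0,m]}$ given $\cF_{0,m}$ agrees with $\Pb_s(\,\cdot\mid w_Q)$ up to an exponentially small relative error. Finally, $\Psi_n$ is a sum of fewer than $n$ of the $\psi_j$.

In the rest of the proof, $s$ and $j$ are fixed. We use the following lemma several times.

\begin{lemma}\label{cover}
Let $\mathcal P$ be a partition, $E$ an event, and $B(x)$ the set of points related to $x$ by a symmetric relation. Suppose that each $B(x)\cap E$ meets at most $L$ atoms of $\mathcal P$. Then $\Pb(B(x))\le n^{10}L\,\Pb(\mathcal P(x))$ for all $x\in E$ outside a set of probability at most $n^{-10}$.
\end{lemma}
\begin{proof}
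By symmetry,
\[
\int_E\frac{\Pb(B(x))}{\Pb(\mathcal P(x))}\,d\Pb(x)=\int\!\!\int_{B(x')\cap E}\frac{d\Pb(x)}{\Pb(\mathcal P(x))}\,d\Pb(x')\le L .
\]
Now apply Markov's inequality.
\end{proof}

\section{The growth of clusters}\label{s:growth}

Primes will denote the quantities attached to $x'$. Define the \emph{cluster}
\[
B_q(x;r,\Theta)=\{x':\ w'_q=w_q,\ \ \dd(s_q,s'_q)\le r\hbar,\ \ |t_q-t'_q|\le\Theta\hbar\},
\]
and put $\Theta_q=(6Q-q)K$. We call a regular grid time $q$ a \emph{spread time} for $x$ if
\[
\Pb(B_q(x;K,\Theta_q))\ge n^{25}\,\Pb(B_q(x;3,\Theta_q)).
\]
At such a time, most words with nearly the same height as $x$ and a nearby unstable leaf can still be told apart from $x$ at the frequency $1/\hbar$.

\begin{proposition}\label{spread}
There is $c>0$ such that, outside a negligible event, every $x\in\cG_n$ has at least $cn/\log n$ spread times.
\end{proposition}
\begin{proof}
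We follow the quantity
\[
J_q=\log\bigl(\Pb(B_q(x;3,\Theta_q))/\Pb(x_{[0,q]})\bigr)
\]
along the regular grid times. Outside a negligible event, the following four statements hold.
\begin{itemize}
\item[(1)] $\Pb(x_{[0,m]})\le e^{-(1+\epsilon/2)n}$.
\item[(2)] The word $w_*$ occurs in every subword of $x_{[-4k,Q]}$ of length $2k$.
\item[(3)] For all regular grid times $q$ and integers $1\le a\le c_2n/l$,
\[
\Pb(B_q(x;K^a,\Theta_q+K^a))\le e^{C_3al}\,\Pb(B_q(x;3,\Theta_q)).
\]
\item[(4)] For all grid times $q\ge Q-k$, we have $\Pb(B_q(x;3,\Theta_q))\ge n^{-12}\hbar\,\Pb(w_q)$.
\end{itemize}
Statements (1) and (2) are large deviation estimates.

For (3), fix a maximal $\hbar$-separated set of pasts. Partition the words according to $w_q$, $\lfloor t_q/\hbar\rfloor$ and the point of that set nearest to $s_q$. The atom of $x$ lies in $B_q(x;3,\Theta_q)$. By Lemma \ref{near}(i), a cluster $B_q(\,\cdot\,;K^a,\Theta_q+K^a)$ containing a word that is regular at $q$ meets at most $CQ(CK^a)^{R+1}$ atoms. So Lemma \ref{cover} gives (3).

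For (4), note that two words with the same record at such a time have pasts within $e^{-2n}$. Apply Lemma \ref{cover} to the relation $w'_q=w_q$ and the partition by $(w_q,\lfloor t_q/\hbar\rfloor)$, with $L=Cn/\hbar$.

Let $x\in\cG_n$ satisfy (1)--(4). The first regular grid time is $o(n)$, so $J_q\le o(n)$ there. The last one is at least $Q-k$. There we have $\Pb(x_{[0,q]})\le C\,\Pb(x_{[0,m]})\Pb(w_q)$. So (1) and (4) give $J_q\ge\epsilon n/2-O(\log n)$.

Now let $q<q'=q+al$ be consecutive regular grid times. Then $al=o(n)$. Put $b=x_{[q,q']}$. We claim that
\begin{equation}\label{incl}
B_{q'}(x;3,\Theta_{q'})\subset B_q(x;K^a,\Theta_{q'}+K^a)\cap\{x'_{[q,q']}=b\}.
\end{equation}
Let $x'$ belong to the left side. By Lemma \ref{near}(ii), $\rho(s_{q'},s'_{q'};u)\le e^{-0.6n}\le e^{-2C_0k}$. By (2) and (M2), these two pasts agree to depth $2k$. Hence $x'_{[q,q']}=b$ and $w'_q=w_q$.

Let $v$ be the tame past that (R1) attaches to $s_q$. Then $\dd(v,s'_q)<\infty$ and $\dd(vb,s'_qb)\le e^{-0.78n}$. So $s'_q\in\cN(v)$ by Lemma \ref{near}(iii). Part (ii) now gives $\dd(s_q,s'_q)\le4(\log n)e^{Ral}\hbar\le K^a\hbar$. The increments $c(s_q,b)$ and $c(s'_q,b)$ of the heights differ by at most the same amount. This proves \eqref{incl}.

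All words in a cluster at time $q$ have the same last $k+1$ symbols. So \eqref{incl} and the Markov property give
\[
J_{q'}-J_q\le\log\frac{\Pb(B_q(x;K^a,\Theta_{q'}+K^a))}{\Pb(B_q(x;3,\Theta_q))}.
\]
By (3), this is always at most $C_3al$. If $a=1$ and $q$ is not a spread time, it is at most $25\log n$, because $\Theta_{q'}+K\le\Theta_q$. The steps with $a\ge2$ have total length at most $2\kappa_nQ=o(n)$. So, if $x$ has $Z$ spread times,
\[
\epsilon n/2-o(n)\le25(Q/l)\log n+C_3lZ\le\epsilon n/4+C_3lZ .\qedhere
\]
\end{proof}

\begin{corollary}\label{check}
There are grid times $q_1<\dots<q_I<q_{I+1}=Q$, independent of $x_{[0,Q]}$, with $q_{i+1}-q_i\ge M_0l$ and with the following property. Outside a negligible event, every $x\in\cG_n$ has at least $c'n/\log n$ spread times among $q_1,\dots,q_I$. Here $c'>0$ is a constant.
\end{corollary}
\begin{proof}
Toss a fair coin at each grid time. Select the times at which a head is followed by $M_0$ tails. Selections at times more than $M_0l$ apart are independent. So, for any given set of $cn/\log n$ grid times, at least $c'n/\log n$ of them are selected, except with probability at most $e^{-\sqrt n}$. Fubini's theorem gives a suitable outcome of the tosses.
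\end{proof}

\section{The cancellation in clusters}\label{s:canc}

\subsection{Merging nearby leaves}
We define inductively a substitute past $\tilde s_i$, a substitute height $\tilde t_i$, a coarse height $y_i\in K\hbar\mathbb Z$ and two counters $N_i$ and $Z_i$. All are functions of $x_{[0,q_i]}$. The \emph{state} at step $i$ is
\[
\Xi_i=(\tilde s_i,\,w_{q_i},\,y_i,\,N_i,\,Z_i).
\]
It does not include $\tilde t_i$. We start with $\tilde s_1=s_{q_1}$, $\tilde t_1=t_{q_1}$ and $Z_1=0$. We let $y_1$ be the point of $K\hbar\mathbb Z$ nearest to $t_{q_1}$, and $N_1$ the number of irregular grid times up to $q_1$.

Fix a maximal $K\hbar$-separated set of pasts. If $\tilde s_i\in\cR$, let $\bar s_i$ be the point of this set nearest to $\tilde s_i$. Otherwise let $\bar s_i=\tilde s_i$. We make four definitions.
\begin{itemize}
\item The \emph{cell} of a state is $(\bar s_i,w_{q_i},y_i,N_i,Z_i,\mathbf 1_\cR(\tilde s_i))$.
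\item A state is \emph{light} if $\tilde s_i\in\cR$ and, given its cell, the conditional probability that the substitute past is within $\hbar$ of its own is at most $n^{-10}$.
\item The \emph{group} $\Gamma_i$ is the cell together with the information whether the state is light.
\item A group is \emph{scattered} if it consists of light states and carries at least a fraction $2n^{-10}$ of the mass of its cell.
\end{itemize}
In a scattered group, the $\hbar$-ball about any substitute past has conditional probability at most $1/2$.

With $b_i=x_{[q_i,q_{i+1}]}$ we put
\[
\tilde s_{i+1}=\bar s_ib_i,\qquad\tilde t_{i+1}=\tilde t_i+c(\tilde s_i,b_i),\qquad Z_{i+1}=Z_i+\mathbf 1_{\{\Gamma_i\text{ is scattered}\}}.
\]
We let $y_{i+1}$ be the point of $K\hbar\mathbb Z$ nearest to $y_i+c(\bar s_i,b_i)$. We let $N_{i+1}-N_i$ be the number of grid times $q\in(q_i,q_{i+1}]$ with $\bar s_ix_{[q_i,q]}\notin\cR$. By construction, $\Gamma_i$ is a function of $\Xi_i$, and $\Xi_{i+1}$ is a function of $(\Gamma_i,b_i)$.

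By \eqref{coc} and \eqref{freeze}, the uniform distance between the functions $t_{q_i}+D_{s_{q_i}}$ and $\tilde t_i+D_{\tilde s_i}$ grows by at most $n^{-10}\hbar$ at each step. The distance between $y_i$ and $\tilde t_i$ grows by at most $2K\hbar$. Hence
\begin{equation}\label{err}
|t_{q_i}-\tilde t_i|\le n^{-8}\hbar,\qquad\dd(s_{q_i},\tilde s_i)\le n^{-8}\hbar,\qquad|y_i-\tilde t_i|\le2QK\hbar .
\end{equation}

\begin{lemma}\label{same}
Up to a negligible event, $\cG_n$ coincides with
\[
\cG'=\{N_{I+1}\le\kappa_nQ/l,\ \ Z_{I+1}\ge c'n/\log n\}.
\]
\end{lemma}
\begin{proof}
By (R2) we may assume that $s_q\notin\partial\cR$ at all grid times. The substitute pasts are within $2K\hbar\le e^{-0.85n}$ of the true ones, so they are regular exactly when the true ones are. Thus $N_{I+1}$ is the true number of irregular grid times. By Corollary \ref{check}, it remains to show that $\Gamma_i$ is scattered whenever $q_i$ is a spread time, outside a negligible event.

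Write $q=q_i$. By Lemma \ref{near}(i) and \eqref{err}, the words with $\tilde s_i\in\cR$ in a cluster $B_q(\,\cdot\,;K,\Theta_q)$ give $O(1)$ values of $\bar s_i$. They give $O(Q)$ values of each of $y_i$, $N_i$ and $Z_i$. So they lie in at most $n^4$ cells. By Lemma \ref{cover}, outside an event of probability $n^{-10}$, the cell of $x$ at a spread time has probability at least
\[
n^{-14}\,\Pb(B_q(x;K,\Theta_q))\ge n^{11}\,\Pb(B_q(x;3,\Theta_q)).
\]
By \eqref{err} and $\Theta_q\ge5QK$, the words of this cell whose substitute past is within $\hbar$ of $\tilde s_i$ lie in $B_q(x;3,\Theta_q)$. So the state is light. Finally, the probability that the state is light and its group is not scattered is at most $2n^{-10}$.
\end{proof}

\subsection{The main estimate}
For $1\le\hbar|\omega|\le6$, put $\Phi_i(\omega)=\E[\exp(\sqrt{-1}\,\omega\tilde t_i)\mid\Xi_i]$. Let $\vartheta=1-n^{-1/2}$.

\begin{lemma}\label{key}
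The sequence $\E[\vartheta^{-Z_i}|\Phi_i(\omega)|^2]$ is non-increasing in $i$.
\end{lemma}
\begin{proof}
Fix a group $\Gamma$ at step $i$. Let $p_\Xi$ be the conditional probabilities of its states, and $\tilde s_\Xi$ their substitute pasts. Given the record, $b_i$ is independent of $x_{[0,q_i]}$. Hence
\[
V(b):=\E[\exp(\sqrt{-1}\,\omega\tilde t_{i+1})\mid\Gamma_i=\Gamma,\ b_i=b]=\sum_\Xi p_\Xi\,\Phi_i(\Xi)\exp(\sqrt{-1}\,\omega\,c(\tilde s_\Xi,b)).
\]
The mean of $|V(b)|^2$ over $b$ is therefore at most
\[
\sum_{\Xi,\Xi'}p_\Xi p_{\Xi'}|\Phi_i(\Xi)|\,|\Phi_i(\Xi')|\,\beta(\Xi,\Xi')\le\sum_\Xi p_\Xi|\Phi_i(\Xi)|^2\sum_{\Xi'}p_{\Xi'}\beta(\Xi,\Xi'),
\]
where
\[
\beta(\Xi,\Xi')=\bigl|\E_b\exp\bigl(\sqrt{-1}\,\omega\,(D_{\tilde s_\Xi}-D_{\tilde s_{\Xi'}})(bu^*)\bigr)\bigr|\le1 .
\]

Suppose that $\Gamma$ is scattered. Its substitute pasts are regular and within $2K\hbar$ of each other. Let $v$ be the tame past that (R1) attaches to $\tilde s_\Xi$. The law of $b$ agrees with $\mu_v$ up to an exponentially small error. By \eqref{freeze}, the phase in $\beta$ is constant on $[b]$ up to $6n^{-10}$. So (R1) gives
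\[
\beta(\Xi,\Xi')\le1-n^{-1/3}+O(n^{-10})\qquad\text{if }\dd(\tilde s_\Xi,\tilde s_{\Xi'})>\hbar .
\]
For each $\Xi$, these $\Xi'$ have total weight at least $1/2$. Thus the inner sum is at most $\vartheta$ for a scattered group, and at most $1$ for any other.

Finally, $Z_i$ and $Z_{i+1}$ are functions of $\Gamma_i$. The state $\Xi_{i+1}$ contains $Z_{i+1}$ and is a function of $(\Gamma_i,b_i)$. So Jensen's inequality completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{dyadic}]
By Lemma \ref{key},
\[
\E[\mathbf 1_{\cG'}|\Phi_{I+1}(\omega)|^2]\le\vartheta^{c'n/\log n}\le\exp(-n^{1/3}).
\]
Let $\nu$ be the conditional law of $\tilde t_{I+1}$ given $\Xi_{I+1}$. Its characteristic function is $\Phi_{I+1}$. By \eqref{err}, it is supported within $2QK\hbar$ of $y_{I+1}$.

Put $L=n^{10}QK$. Within distance $L\hbar$ of $y_{I+1}$ we use the Schwarz inequality and Plancherel's formula. Farther away we use the rapid decay of $\varphi$. This gives
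\[
\|\psi_j*\nu\|_1\le C\Bigl(L\hbar\int_{1\le\hbar|\omega|\le6}|\Phi_{I+1}(\omega)|^2\,d\omega\Bigr)^{1/2}+Cn^{-10}.
\]
The event $\cG'$ is determined by $\Xi_{I+1}$, and $L$ is bounded by a power of $n$. Hence $\langle\cG',\tilde t_{I+1}\mid\Xi_{I+1}\rangle_{\psi_j}=O(n^{-10})$.

The state $\Xi_{I+1}$ determines $w_Q$, so the same bound holds when we condition only on $w_Q$. Replacing $\tilde t_{I+1}$ by $t_Q$ costs $O(n^{-8})$, by \eqref{err}. Replacing $\cG'$ by $\cG_n$ costs $O(n^{-6})$ on average over $s$, by Lemma \ref{same}. This proves the proposition, and with it Theorems \ref{band}, \ref{llt} and \ref{main}.
\end{proof}

\appendix
\section{Proof of Lemma \ref{sep}}

Split $a=x_{[0,r]}$ into two halves, $a=a'a''$. By \eqref{coc}, $\Delta(a)$ is the supremum of
\[
|(D_{s'}-D_s)(u)-(D_{s'}-D_s)(u')|
\]
over pasts $s,s'$ ending in $a'$ and futures $u,u'\in[a'']$. By Lemma \ref{contact} and Taylor's formula, this expression is at most
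\[
C\bigl(\rho(s,s';u)^2+\rho(s,s';u')^2+|\xi(s,u)-\xi(s,u')|^2\bigr).
\]

Choose $\chi'<\chi''<\chi$. The flow preserves $d\alpha$, so its largest negative exponent is $-\chi$. Hence, for large $L$, the continuous function
\[
\phi(x)=\log\|DF^{S_L\tau(x)}|_{E^s(\pi x)}\|
\]
has mean less than $-\chi''\bar\tau L$.

Cut $a'$ into blocks of length $L$. At the beginning of $a'$, the orbits of $\pi(s,u)$ and $\pi(s',u)$ lie on one local stable leaf. Afterwards they approach each other, and the orbit of $\pi(x)$, exponentially fast. Fix $\epsilon>0$. By uniform continuity, the $i$-th block multiplies their distance along the leaf by at most $\exp(\phi(\sigma^{iL}x)+\epsilon)$, apart from a bounded number of blocks. For small $\epsilon$, the ergodic theorem for $\sigma^L$ gives
\[
\rho(s,s';u)\le e^{-\chi''\bar\tau r/2}
\]
for all such $s,s',u$, with probability tending to $1$. The same argument for the reversed flow along $a''$ gives this bound for $|\xi(s,u)-\xi(s,u')|$. Hence $\Delta(a)\le Ce^{-\chi''\bar\tau r}$, and the lemma follows.

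\end{document}
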